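\documentclass[11pt, a4paper, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb, enumerate}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rk}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\inv}{^{-1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cc}{\langle c \rangle}

\title[Characters and conjugacy in free groups]{Characters and conjugacy in free groups and applications to length spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Non-conjugate elements of a free group can have the same trace in all representations in $SL_2(\C)$, and this forces multiplicities in the length spectrum of every closed hyperbolic surface. We show that such coincidences are rare. In a free group of rank at least three, almost every word is determined up to conjugation and inversion by its $SL_2$-character, and up to conjugation by its $SL_3$-character. Furthermore, in every genus, a generic closed hyperbolic surface has at least $e^L/L^C$ distinct lengths of closed geodesics up to $L$. This is sharp up to the power of $L$.
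\end{abstract}

\maketitle

\section*{Introduction}

In \cite{Horowitz}, Robert Horowitz constructed arbitrarily large sets of pairwise non-conjugate elements of a free group which have the same trace in every representation in $SL_2(\C)$. In \cite{Randol}, Burton Randol deduced that the length spectrum of a closed hyperbolic surface has unbounded multiplicities. These multiplicities survive every deformation of the metric. They were studied further by Ginzburg and Rudnick \cite{GR}, by Leininger \cite{Leininger} and by Kapovich, Levitt, Schupp and Shpilrain \cite{KLSS}, but no classification is known.

This paper is about how common they are. There are two natural forms of the problem. The first asks whether a typical word shares its character with anything other than its conjugates and their inverses. Ginzburg and Rudnick investigated conditions on a word which exclude such a companion, but we know of no earlier result that applies to a positive proportion of all words. Whether companions exist at all for $SL_3(\C)$ is a folklore question, see \cite{LLM} and Problem 10.9 in \cite{Kapovich}.

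The second form asks how many distinct lengths up to $L$ a generic closed surface has. The number of closed geodesics has order $e^L/L$, whereas an arithmetic surface has only $O(e^{L/2})$ lengths, see \cite{LuoSarnak, Schmutz}. The strongest earlier result known to us, which we quote from memory, is due to Hao \cite{Hao}: in genus at least three, and for each $\varepsilon>0$, the surfaces whose number of lengths grows at least like $e^{(1-\varepsilon)L}$ form a set of positive Weil--Petersson volume.

In \cite{Shalile}, Armin Shalile compares conjugacy with equality of characters for Brauer diagrams. He closes a diagram up and reads off cyclic strings of through arcs, upper arcs and lower arcs. Up to shifting and reversing, these strings form a complete conjugacy invariant, the generalized cycle type, and characters retain only a part of it. Cutting a cyclic word at the occurrences of one generator produces a string of the same kind, whose arcs now carry labels. The leading term of the character sees the arcs but not their order. We will show that the lower terms recover the order, provided that the string contains a suitable through arc followed by a suitable upper arc. The first of these arcs creates a simple zero of the trace, and the second separates what this zero records about the two directions along the string.

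In Theorem~\ref{thm almost all} we use this to settle the first problem in every rank $r\geq 3$: almost every word has no companion. It follows that almost every word is determined up to conjugacy by its $SL_3$-character, see Corollary~\ref{cor consequences}. In Theorem~\ref{thm surfaces} we settle the second problem up to a polynomial factor. In every genus, and outside a countable union of proper analytic subsets of Teichm\"uller space, there are at least $e^L/L^C$ distinct lengths. The analogous count for the free group of rank two is Proposition~\ref{prop rank two}.

We remark that the use of leading terms of trace polynomials goes back to Horowitz and Southcott \cite{Horowitz, Southcott}. The comparison of two strings at their first disagreement is modelled on the continued fraction method in the inverse spectral theory of Jacobi matrices, see \cite{GS}. In rank two and for closed surfaces we obtain only the counts stated above. We do not prove that almost every element is determined by its character in those two cases.

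\section{Preliminaries}

\subsection{Conjugacy via characters}
Let $F_r$ be free on $x_1,\ldots,x_r$, where $r \geq 2$. Throughout, $x=x_r$ and $K=\langle x_1,\ldots,x_{r-1}\rangle$. For $1 \neq g \in K$ we denote by $Z(g)$ the centralizer of $g$ in $K$, which is the maximal cyclic subgroup containing $g$. For vectors $p,q$ of size two we write $[p,q]=\det(p,q)$, and $e_1,e_2$ is the standard basis.

\begin{defn}
Two elements $u,v \in F_r$ are \emph{$\chi$-conjugate} if $\tr\rho(u)=\tr\rho(v)$ for all $\rho: F_r \to SL_2(\C)$. An element $w$ is \emph{rigid} if everything $\chi$-conjugate to it is conjugate to $w$ or to $w\inv$.
\end{defn}

\begin{rk}
Every element is $\chi$-conjugate to its inverse. Since $\chi$-conjugacy is a polynomial identity with integer coefficients, it implies equality of traces over every field of characteristic $0$.
\end{rk}

\subsection{Schottky groups}
\label{section schottky}
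Fix a representation $\rho_S: K \to SL_2(\C)$ which identifies $K$ with a Schottky group. Every $g \neq 1$ then has two distinct fixed points on the projective line, and the stabilizer in $K$ of either point is $Z(g)$. The quadratic form $p \mapsto [p,\rho_S(g)p]$ is a product of two linear forms, vanishing at these two points.

\subsection{Fuchsian groups}
\label{section fuchsian}
Let $\Gamma$ be the fundamental group of a closed orientable hyperbolic surface, let $o$ be a point of the hyperbolic plane, and put $\|g\|=d(o,go)$. We need the following standard facts, see \cite{Buser} for background.
\begin{enumerate}[(i)]
\item For $R \geq 1$, the number of $g \in \Gamma$ with $\|g\| \leq R$ lies between two positive constant multiples of $e^R$. The number of closed geodesics of length at most $L$ is $O(e^L/L)$.
\item For the fundamental group of a proper compact subsurface with geodesic boundary, the number of elements with $\|g\|\leq R$ is $O(e^{\theta R})$ for some $\theta<1$, see \cite{Beardon, Patterson}. In such a subgroup, word length is comparable to $\|\cdot\|$.
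\item The holonomy lifts to $SL_2(\R)$, and an element whose closed geodesic has length $\ell$ has trace $\pm 2\cosh(\ell/2)$. Length functions are real analytic on Teichm\"uller space. Two axes with a common endpoint coincide.
\end{enumerate}

\section{Chains of matrices}
In this section we determine what two products of matrices have in common if their traces vanish simultaneously. Let $E$ be a field, let $\mathcal{O}=E[[t]]$, and denote reduction modulo $t$ by a bar. Put $D=\diag(1,t)$, and write $\alpha(M)$ for the upper left entry of a matrix $M$.

\begin{defn}
A \emph{chain} of length $N$ is a product
$$W=DM_1DM_2 \cdots DM_{N-1}D,$$
where each $M_i \in SL_2(\mathcal{O})$ and each $\alpha_i=\alpha(M_i)$ is a unit. Then $\det W=t^N$, and $W_{11} \equiv \prod_i \alpha_i \pmod t$ is a unit. We put
$$\xi=W_{21}/W_{11}, \qquad \eta=W_{12}/W_{11}.$$
Both lie in $t\mathcal{O}$.
\end{defn}

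In the next two lemmas, $W$ and $W'$ are chains of the same length $N$, and primes refer to $W'$.

\begin{lem}
\label{lem ends}
\begin{enumerate}[(i)]
\item Suppose $M_i=M_i'$ for $i<k$, and let $d$ be the determinant formed by the first columns of $M_k$ and $M_k'$. Then
$$\xi'-\xi=t^k(\Delta+O(t)), \qquad \Delta=\frac{\bar d}{\bar\alpha_k \bar\alpha_k' \prod_{i<k}\bar\alpha_i^2}.$$
\item Suppose $M_i=M_i'$ for $i>j$, and let $d^*$ be the determinant formed by the first rows of $M_j$ and $M_j'$. Then
$$\eta'-\eta=t^{N-j}(\Delta^*+O(t)), \qquad \Delta^*=\frac{\bar d^*}{\bar\alpha_j \bar\alpha_j' \prod_{i>j}\bar\alpha_i^2}.$$
\end{enumerate}
\end{lem}

\begin{proof}
Write $W=GM_kV$ and $W'=GM_k'V'$ with $G=DM_1\cdots M_{k-1}D$. Since $\det G=t^k$, we have
$$W_{11}W_{11}'(\xi'-\xi)=[We_1,W'e_1]=t^k[M_kVe_1,M_k'V'e_1].$$
Modulo $t$ we have $Ve_1 \equiv (\prod_{i>k}\alpha_i)e_1$, and similarly for $V'$. Dividing by $W_{11}W_{11}'$ gives (i). Part (ii) follows by transposition.
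\end{proof}

\begin{lem}
\label{lem balance}
Let $M_0 \in SL_2(\mathcal{O})$ satisfy $\tr(M_0W)=\tr(M_0W')=0$. Suppose that
$$\xi'-\xi=t^k(\Delta+O(t)), \qquad \eta'-\eta=t^{l}(\Delta^*+O(t)),$$
where $\Delta,\Delta^* \in E^{\times}$ and $k,l<N$. Let $\beta$ and $\gamma$ be the upper right and lower left entries of $M_0$. Then $\bar\beta\bar\gamma=-1$, $k=l$, and $\bar\beta\Delta+\bar\gamma\Delta^*=0$.
\end{lem}

\begin{proof}
Let $\alpha$ and $\delta$ be the diagonal entries of $M_0$. From $\det W=t^N$ we get $W_{22}/W_{11} \equiv \xi\eta \pmod{t^N}$. Hence
$$\alpha+\beta\xi+\gamma\eta+\delta\xi\eta \equiv 0 \pmod{t^N},$$
and the same holds for $\xi',\eta'$. In particular $\bar\alpha=0$, so that $\bar\beta\bar\gamma=-1$. Subtracting the two congruences gives
$$(\beta+\delta\eta')(\xi'-\xi)+(\gamma+\delta\xi)(\eta'-\eta) \equiv 0 \pmod{t^N}.$$
The two summands have orders $k$ and $l$, both less than $N$. Their leading terms must therefore cancel.
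\end{proof}

\section{The generalized cycle type of a word}

\subsection{Definition}
The following is the analogue for words of the invariant in Section 2 of \cite{Shalile}.

\begin{defn}
Suppose that $w \in F_r$ is not conjugate into $K$. Then $w$ is conjugate to a cyclically reduced word
$$x^{\varepsilon_0}z_0\,x^{\varepsilon_1}z_1 \cdots x^{\varepsilon_{N-1}}z_{N-1}, \qquad \varepsilon_i=\pm 1,\ z_i \in K.$$
Its \emph{arcs} are the triples $a_i=(\varepsilon_i,z_i,\varepsilon_{i+1})$, with indices modulo $N$. The \emph{generalized cycle type} of $w$ is the string $(a_0,\ldots,a_{N-1})$, taken up to cyclic shifts. We call
\begin{itemize}
\item $(+,z,+)$ and $(-,z\inv,-)$ \emph{through arcs} with label $z$,
\item $(+,z,-)$ an \emph{upper arc} with label $z$,
\item $(-,z,+)$ a \emph{lower arc} with label $z$.
\end{itemize}
\end{defn}

\begin{ex}
The word $x\,x_1\,x\,x_2\,x\inv x_1x_2$ has the arcs $(+,x_1,+)$, $(+,x_2,-)$ and $(-,x_1x_2,+)$. These are a through arc, an upper arc and a lower arc.
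\end{ex}

\begin{rk}
As for Brauer diagrams, upper and lower arcs alternate. Their labels are non-trivial. The generalized cycle type determines the conjugacy class. Inverting $w$ reverses the string and replaces $(\varepsilon,z,\varepsilon')$ by $(-\varepsilon',z\inv,-\varepsilon)$.
\end{rk}

\subsection{The leading term of the character}
Let $\rho$ be a representation of $K$ in $SL_2$, let $p_+,p_-$ be independent vectors, and let $t=s^2$. Extend $\rho$ to $F_r$ by $\rho(x)p_+=s\inv p_+$ and $\rho(x)p_-=sp_-$. With the matrices $P_+=(p_+,p_-)$ and $P_-=(p_-,-p_+)$ we have $\rho(x^{\varepsilon})=s\inv P_\varepsilon DP_\varepsilon\inv$. For an arc $a=(\varepsilon,z,\varepsilon')$ put $M(a)=P_\varepsilon\inv\rho(z)P_{\varepsilon'}$. This matrix has determinant one, and
\begin{align}
s^N\tr\rho(w)&=\tr\big(M(a_0)DM(a_1)D\cdots M(a_{N-1})D\big), \label{eqn trace}\\
\alpha(M(a))&=\pm[p_{-\varepsilon},\rho(z)p_{\varepsilon'}]\,/\,[p_+,p_-]. \label{eqn alpha}
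\end{align}

\begin{lem}
\label{lem leading}
Let $u$ and $v$ be $\chi$-conjugate, and suppose $u$ is not conjugate into $K$. Then neither is $v$, and $u$ and $v$ have the same number of arcs. Moreover they have
\begin{enumerate}[(i)]
\item the same multiset of labels of through arcs,
\item the same multiset of subgroups $Z(z)$, where $z$ runs over the labels of the upper arcs, and likewise for the lower arcs.
\end{enumerate}
\end{lem}

\begin{proof}
Take $\rho=\rho_S$ on $K$. At $t=0$ the right side of (\ref{eqn trace}) is $\prod_i\alpha(M(a_i))$. Up to sign, the numerator in (\ref{eqn alpha}) is
$$[p_-,\rho(z)p_+], \qquad [p_-,\rho(z)p_-] \qquad\text{or}\qquad [p_+,\rho(z)p_+]$$
for a through, upper or lower arc with label $z$. None of these polynomials is zero. So $N$ is the order of the pole of the trace at $s=0$, and the product of the numerators is determined up to sign. Forms of the first kind are irreducible, and two of them are proportional only if their labels agree. By Section~\ref{section schottky}, the other forms split into two linear forms, either of which determines $Z(z)$. The claim follows from unique factorization.
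\end{proof}

\subsection{Comparing two strings}
We now choose the eigenvectors of $x$ so that one through arc $(+,y,+)$ produces a zero of the trace.

\begin{defn}
Fix $1 \neq y \in K$, and put $g_+=1$ and $g_-=y$. For an arc $a=(\varepsilon,z,\varepsilon')$ let
$$\hat a=g_{-\varepsilon}\inv\, z\, g_{\varepsilon'} \in K.$$
Thus $\hat a$ is $(y\inv z)^{\pm1}$, $y\inv zy$ or $z$ for a through, upper or lower arc with label $z$.
\end{defn}

\begin{rk}
\label{rk equal hats}
Let $a \neq b$ be arcs with the same first sign or the same last sign. If $\hat a=\hat b$, then their other signs differ, so exactly one of them is a through arc.
\end{rk}

\begin{prop}
\label{prop compare}
Let $E$ be a field of characteristic $0$, let $\rho:K \to SL_2(E)$, and let $q \in E^2$ be such that $Q(g)=[q,\rho(g)q]$ is non-zero for all $g \neq 1$. Let $u$ and $v$ be $\chi$-conjugate, with strings $(a_0,\ldots,a_{N-1}) \neq (b_0,\ldots,b_{N-1})$. Suppose that $a_0=b_0=(+,y,+)$ with $y \neq 1$, and that $\hat a_i \neq 1 \neq \hat b_i$ for $i \geq 1$.

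Let $k$ be the least and $j$ the greatest index at which the strings differ. If $\hat a_k \neq \hat b_k$ and $\hat a_j \neq \hat b_j$, then
\begin{equation}
\label{eqn compare}
\frac{Q(\hat a_k\inv\hat b_k)}{Q(\hat a_k)Q(\hat b_k)\prod_{0<i<k}Q(\hat a_i)^2}
=\pm\frac{Q(\hat a_j\hat b_j\inv)}{Q(\hat a_j)Q(\hat b_j)\prod_{j<i<N}Q(\hat a_i)^2}.
\end{equation}
\end{prop}

\begin{proof}
Let $e$ be an indeterminate, and put $p_+=q$ and $p_-=\rho(y)q+eq$. Then $[p_+,p_-]=Q(y)$. So the right side of (\ref{eqn trace}) is a polynomial $f(e,t)$ over $E$, and it is the same for $u$ and $v$. By (\ref{eqn alpha}) we have $\alpha(M(a_0))=\pm e$. At $e=0$ we have $p_\varepsilon=\rho(g_\varepsilon)q$, so that
$$\alpha(M(a))=\pm Q(\hat a)/Q(y)$$
for every arc $a$. Hence $e=0$ is a simple zero of $f(e,0)$. By Hensel's lemma there is $e(t) \in t\mathcal{O}$ with $f(e(t),t)=0$.

Substitute this value for $e$. The arcs of positive index then define two chains $W,W'$, and $M_0=M(a_0)$ satisfies $\tr(M_0W)=\tr(M_0W')=0$. The matrix $\bar M_0$ represents $\rho(y)$ in the basis $q,\rho(y)q$, so $\bar\beta=-1$ and $\bar\gamma=1$.

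The arcs $a_k=(\varepsilon,z,\varepsilon')$ and $b_k=(\varepsilon,\tilde z,\tilde\varepsilon')$ have the same first sign. In the notation of Lemma~\ref{lem ends},
$$\bar d=[\rho(zg_{\varepsilon'})q,\rho(\tilde zg_{\tilde\varepsilon'})q]/Q(y)=Q(\hat a_k\inv\hat b_k)/Q(y).$$
The arcs $a_j$ and $b_j$ have the same last sign. The first row of $M(\varepsilon,z,\varepsilon')$ is the linear form $\pm[\rho(z)\inv p_{-\varepsilon},\,\cdot\,]/Q(y)$ composed with $P_{\varepsilon'}$. This gives $\bar d^*=\pm Q(\hat a_j\hat b_j\inv)/Q(y)$.

Both determinants are non-zero, so Lemma~\ref{lem balance} yields $k=N-j$ and $\Delta=\Delta^*$. Up to sign, $\Delta$ and $\Delta^*$ are the two sides of (\ref{eqn compare}) multiplied by $Q(y)^{2k-1}$.
\end{proof}

\section{$\chi$-conjugacy classes in free groups}

\subsection{A sufficient condition for rigidity}

\begin{defn}
\label{defn marked}
A word is \emph{marked} if its string can be shifted so that $a_0=(+,y,+)$ with $y \neq 1$, the next arc $a_1$ is an upper arc, and the following hold for the arcs $a_1,\ldots,a_{N-1}$:
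\begin{enumerate}[(M1)]
\item None of them is a through arc with label $y$. Equivalently, all $\hat a_i \neq 1$.
\item If $a_i$ is a through arc and $a_l$ is not, then $\hat a_i$ and $\hat a_l$ do not commute.
\item The element $\hat a_1$ commutes with no $\hat a_i$ for $i \geq 2$.
\end{enumerate}
\end{defn}

\begin{thm}
\label{thm marked}
Every marked word is rigid.
\end{thm}

\begin{proof}
Let $u$ be marked, and let $v$ be $\chi$-conjugate to $u$. By Lemma~\ref{lem leading}, $v$ has exactly one through arc with label $y$. After inverting $v$ if necessary and shifting its string, we may assume that $b_0=a_0$. Suppose that the two strings differ.

Put $Z=Z(\hat a_1)$. Lemma~\ref{lem leading} gives a bijection between the remaining arcs of $u$ and those of $v$ which preserves the kind of an arc $a$ and the subgroup $Z(\hat a)$. This has two consequences. First, by (M2) and Remark~\ref{rk equal hats}, the hypotheses on the strings in Proposition~\ref{prop compare} are satisfied. Second, by (M3), each string has exactly one arc $a$ of positive index with $\hat a \in Z$, and this is an upper arc.

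Apply Proposition~\ref{prop compare} with $E=\C(\omega)$, $\rho=\rho_S$ and $q=(\omega,1)^T$. Let $\omega_0 \in \C$ be a finite fixed point of $\hat a_1$. For $g \neq 1$, the order of $Q(g)$ at $\omega_0$ is $1$ if $g \in Z$ and $0$ otherwise. We compare the orders of the two sides of (\ref{eqn compare}), distinguishing two cases.
\begin{enumerate}[(I)]
\item \emph{Assumption: $k \geq 2$.} The left denominator contains $Q(\hat a_1)^2$, so the left side has negative order. Since $b_1=a_1$, no arc of index at least $2$ in either string contributes a zero at $\omega_0$. As $j \geq k\geq 2$, the right side has non-negative order.
\item \emph{Assumption: $k=1$.} If $\hat b_1 \in Z$, the left side has order $1-2$. Otherwise $\hat a_1\inv\hat b_1 \notin Z$, and it has order $0-1$. The proof of Proposition~\ref{prop compare} showed that $j=N-k=N-1$. The arcs $a_{N-1}$ and $b_{N-1}$ have last sign $+$, so they are not upper arcs. Again the right side has non-negative order.
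\end{enumerate}
Both cases are contradictory. Hence the strings agree, and $v$ is conjugate to $u$.
\end{proof}

\subsection{Almost all words are rigid}

\begin{thm}
\label{thm almost all}
Let $r \geq 3$. Among the cyclically reduced words of length $n$ in $F_r$, the proportion which is not rigid is $O(n^{-1/125})$.
\end{thm}

\begin{proof}
Let $w$ be a uniformly random cyclically reduced word of length $n$. We show that $w$ is marked with the stated probability. Put
$$\nu=2r-1, \qquad \nu_0=2r-3, \qquad \kappa=\log\nu_0/\log\nu.$$
Then $\kappa \geq \log 3/\log 5>0.682$. Let $m_1=\lceil 2.05\log_\nu n\rceil$ and $m_2=\lceil 1.05\log_\nu n\rceil$.

There are $\nu^n+O(1)$ cyclically reduced words of length $n$, which for large $n$ is at least half of all reduced words. So upper bounds on probabilities carry over from reduced words at the cost of a factor $2$. In a random reduced word, each letter after the first is uniform among the $\nu$ permitted ones. Constants below depend only on $r$.

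\subsubsection*{First step: a candidate exists}
We look for a subword $x\,y\,x\,z\,x\inv$ with $y,z \in K$ of lengths $m_1$ and $m_2$. Divide a random reduced word into blocks of length $m_1+m_2+4$. Whatever precedes a block, it consists of a letter of $K$ followed by such a subword with probability at least
$$c\,(\nu_0/\nu)^{m_1+m_2} \geq c'n^{-3.1(1-\kappa)} \geq c'n^{-0.99},$$
where $c,c'>0$. Hence $w$ has no such subword with probability $O(\exp(-c''n^{0.01}/\log n))$, for some $c''>0$.

\subsubsection*{Second step: there are few distinct labels}
The group $K$ has at most $2\nu_0^m$ elements of length $m$. The expected number of arcs of $w$ whose label has length $m$ is $O(n(\nu_0/\nu)^m)$. Use the first bound for $m \leq \log_\nu n$ and the second for larger $m$. This shows that the expected number of distinct labels is $O(n^\kappa)$. By Markov's inequality, there are at most $n^{\kappa(1+1/80)}$ of them, except with probability $O(n^{-\kappa/80})$.

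\subsubsection*{Third step: the candidate is suitable}
Condition on the positions and signs of the letters $x^{\pm1}$ in $w$. The labels are then independent, and each is uniform among the elements of $K$ of its prescribed length. Let $a_0=(+,y,+)$ and $a_1=(+,z,-)$ be the arcs of the first candidate, whose position is determined by the conditioning.

Condition further on all other labels, and let $S$ be the set of these. By the second step we may assume $|S| \leq n^{\kappa(1+1/80)}$. The elements $y$ and $z$ are still independent and uniform, in sets of size at least $n^{2.05\kappa}$ and $n^{1.05\kappa}$.

A coset of an infinite cyclic subgroup $\langle h\rangle$ contains at most $4m+1$ elements of length $m$, because $h^i$ has length at least $|i|$. Now (M1) holds if $y \notin S$. Condition (M2) holds for all $l \neq 1$ if $y$ avoids the cosets $z'Z(z'')$ and $Z(z'')z'$ with $z',z'' \in S$ and $z'' \neq 1$. So $y$ is unsuitable with probability
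$$O(|S|^2m_1n^{-2.05\kappa})=O(n^{-\kappa/40}\log n).$$
Given a suitable $y$, condition (M3) and the case $l=1$ of (M2) hold if $z$ avoids the subgroups $yZ(\hat a_i)y\inv$ for $i \geq 2$. There are at most $3|S|$ of these. So $z$ is unsuitable with probability
$$O(|S|m_2n^{-1.05\kappa})=O(n^{-3\kappa/80}\log n).$$
Since $\kappa/80>1/125$, the result follows from Theorem~\ref{thm marked}.
\end{proof}

\begin{cor}
\label{cor consequences}
Let $r \geq 3$.
\begin{enumerate}[(i)]
\item The cyclically reduced words of length $n$ afford $(1+o(1))(2r-1)^n/2n$ distinct $SL_2$-characters.
\item For all but a proportion $O(n^{-1/125})$ of these words $w$, every element with the same trace as $w$ in all representations in $SL_3(\C)$ is conjugate to $w$.
\item Let $\Sigma$ be a compact orientable surface with boundary and fundamental group $F_r$. Consider its hyperbolic structures with geodesic boundary of arbitrary lengths. Outside a countable union of proper analytic subsets, for all but a proportion $O(n^{-1/125})$ of these words $w$, no other unoriented closed geodesic has the length of $w$.
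\end{enumerate}
\end{cor}

\begin{proof}
\begin{enumerate}[(i)]
\item Only $O(n(2r-1)^{n/2})$ of the words are proper powers. The others fall into classes of size $2n$ under shifting and inversion. Characters are constant on these classes, and different rigid classes have different characters.
\item Such an element is $\chi$-conjugate to $w$. So for rigid $w \neq 1$ it remains to exclude $w\inv$. By Borel's theorem \cite{Borel}, the word map $SL_3(\C)^r \to SL_3(\C)$ of $w$ has Zariski dense image. But $\tr g \neq \tr g\inv$ for generic $g \in SL_3(\C)$.
\item Remove the sets on which two different length functions agree. The lifted holonomies form a non-empty open subset of $SL_2(\R)^r$, which is Zariski dense in the irreducible variety $SL_2(\C)^r$. So elements with the same length function have equal characters up to a global sign. The trivial representation shows that this sign is $+$. Now apply Theorem~\ref{thm almost all}. \qedhere
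\end{enumerate}
\end{proof}

\subsection{The case of rank two}
For $r=2$ the group $K$ is abelian and no word is marked. Proposition~\ref{prop compare} still gives the exponential growth rate of the number of characters.

\begin{prop}
\label{prop rank two}
There is $c>0$ such that, for large $n$, the cyclically reduced words of length $n$ in $F_2$ afford at least $c\,3^n/n^8$ distinct $SL_2$-characters.
\end{prop}

\begin{proof}
Write $h=x_1$, and let $B=\lceil\log_3 n\rceil+B_0$ for a constant $B_0$. Consider the words
$$x\,h^{2B+1}\,x\,h^{6B+3}\,x\inv g,$$
where $g$ is reduced of length $n'=n-8B-7$, begins and ends with $h^{\pm1}$, and does not contain $h^{\pm(B+1)}$. At least $2\cdot3^{n'-2}$ reduced words of length $n'$ begin and end in this way, and $O(n3^{n'-B})$ contain $h^{\pm(B+1)}$. For large $B_0$ there are thus at least $c\,3^n/n^8$ choices of $g$.

Suppose two of these words are $\chi$-conjugate. By Lemma~\ref{lem leading} they have the same number of arcs. Take $y=h^{2B+1}$. For $i \geq 2$ we have $\hat a_i=h^m$, where $B<|m| \leq 3B+1$ for a through arc and $1 \leq |m| \leq B$ otherwise. The same holds for $\hat b_i$. By Remark~\ref{rk equal hats}, Proposition~\ref{prop compare} applies with $E=\C(\sigma)$, $\rho(h)=\diag(\sigma,\sigma\inv)$ and $q=(1,1)^T$, and here $k \geq 2$.

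We have $Q(h^m)=\sigma^{-m}-\sigma^m$. At a primitive $(12B+6)$th root of unity, $Q(\hat a_1)$ has a simple zero. Every other factor in (\ref{eqn compare}) has $0<|m| \leq 6B+2$ and does not vanish there. So the two sides have orders $-2$ and $0$, a contradiction.
\end{proof}

\section{Implications for closed surfaces}
We now cut along a simple closed geodesic in place of a generator. For a closed hyperbolic surface $X$, let $\mathcal{N}_X(L)$ be the number of distinct lengths at most $L$ of closed geodesics.

\begin{thm}
\label{thm surfaces}
Let $\Sigma$ be a closed orientable surface of genus at least two. There is a countable union $\mathcal{E}$ of proper real analytic subsets of its Teichm\"uller space with the following property. For every $X \notin \mathcal{E}$ there is a constant $C$ such that
$$\mathcal{N}_X(L) \geq e^L/L^C$$
for all large $L$. In particular, $L\inv\log\mathcal{N}_X(L)$ tends to $1$.
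\end{thm}

We take $\mathcal{E}$ to be the union of the sets on which two different length functions agree. It then suffices to find, on an arbitrary $X$, at least $e^L/L^C$ closed geodesics of length at most $L$ whose length functions are pairwise different. From now on $X$ is fixed, and $C$ denotes constants which depend only on $X$ and on the fixed choices made below.

\subsection{Arcs of an element}
Choose a separating simple closed geodesic $\Lambda$, of length $\lambda$, which cuts $X$ into $X_1$ and $X_2$. Let $\cA$ be a lift of $\Lambda$, with stabilizer $\cc$, and take the base point $o$ on $\cA$. Then $\Gamma=K_1*_{\cc}K_2$, where $K_j$ is the stabilizer of the region over $X_j$ adjacent to $\cA$.

Distinct lifts $\cA',\cA''$ of $\Lambda$ are at distance at least some $\varepsilon_0>0$. A point of $\cA'$ at distance $a$ from the foot of their common perpendicular has distance $b$ from $\cA''$, where $\sinh b \geq \sinh\varepsilon_0\cosh a$. Consequently, for $B\geq 1$,
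\begin{equation}
\label{eqn diameter}
\operatorname{diam}\{p \in \cA' : d(p,\cA'') \leq B\} \leq 2B+C.
\end{equation}

\begin{defn}
Let $g \in \Gamma\setminus\cc$. The segment from $o$ to $go$ meets successive lifts $\cA_0=\cA,\cA_1,\ldots,\cA_m=g\cA$ of $\Lambda$, in points $o_0=o,o_1,\ldots,o_m=go$. Choose $g_i \in \Gamma$ with $g_i\cA=\cA_i$ and $d(g_io,o_i) \leq \lambda$, taking $g_0=1$ and $g_m=g$. The \emph{arcs} of $g$ are the elements $z_i=g_{i-1}\inv g_i$. We call $g$ \emph{$B$-short} if $d(o_{i-1},o_i) \leq B$ for all $i$.
\end{defn}

Thus $g=z_1\cdots z_m$, and the arcs lie alternately in $K_1\setminus\cc$ and $K_2\setminus\cc$. Also $\|z_i\|$ differs from $d(o_{i-1},o_i)$ by at most $2\lambda$.

\begin{lem}
\label{lem family}
There is a constant $C_0$ such that, for large $R$ and $B=C_0\log R$, there is a set $G$ of at least $e^R/(CR^3)$ elements with the following properties. All $g \in G$ are $B$-short and satisfy $\|g\| \leq R$. They have the same number of arcs, their first arcs lie in the same $K_j$, and their double cosets $\cc g\cc$ are distinct.
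\end{lem}

\begin{proof}
Suppose $\|g\| \leq R$ and $g$ is not $B$-short. Then $g=g_{i-1}\cdot z_i\cdot(g_i\inv g)$ for some $i$, where $\|z_i\| \geq B-2\lambda$ and the three norms have sum at most $R+4\lambda$. By Section~\ref{section fuchsian}, the number of such products is at most
$$C\sum_{b \geq B-2\lambda-1}e^{\theta b}\,R\,e^{R-b} \leq CR\,e^{R-(1-\theta)B},$$
where $b$ runs over integers. For large $C_0$ this is $o(e^R)$. So there are at least $e^R/C$ elements of norm at most $R$ which are $B$-short.

The number of arcs is at most $R/\varepsilon_0$. If $g$ and $c^igc^j$ both have norm at most $R$, then $o$ and $c^{-i}o$ are within $R$ of $g\cA$. Hence $|i| \leq CR$ by (\ref{eqn diameter}), and then $|j| \leq CR$. So each double coset contains at most $CR^2$ of our elements. The pigeonhole principle completes the proof.
\end{proof}

The next lemma describes the first disagreement of two elements of $G$.

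\begin{lem}
\label{lem disagreement}
Let $g \neq g'$ be elements of $G$, with arcs $z_i$ and $z_i'$.
\begin{enumerate}[(i)]
\item For some $k$ we have $g'=z_1\cdots z_{k-1}\,z''\,z_{k+1}'\cdots z_m'$, where $z'' \in \cc z_k'$, $z_k\inv z'' \notin \cc$ and $\|z_k\inv z''\| \leq 4B+C$.
\item For some $j$ we have $g'=z_1'\cdots z_{j-1}'\,z''\,z_{j+1}\cdots z_m$, where $z'' \in z_j'\cc$, $z''z_j\inv \notin \cc$ and $\|z''z_j\inv\| \leq 4B+C$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $g\cA \neq g'\cA$, there is a least $k$ with $\cA_k \neq \cA_k'$. Then $g_{k-1}' \in g_{k-1}\cc$. The element $z''=g_{k-1}\inv g_k'$ gives the required factorization, and $z_k\inv z''=g_k\inv g_k' \notin \cc$.

If $k=1$ then $o_{k-1}=o_{k-1}'$. Otherwise both points lie on $\cA_{k-1}$ and are within $B$ of $\cA_{k-2}$. In either case (\ref{eqn diameter}) gives $d(o_k,o_k') \leq 4B+C$, which proves (i). Part (ii) is the same argument applied to the inverses.
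\end{proof}

\subsection{Twisting along three geodesics}
Let $\rho_0:\Gamma \to SL_2(\R)$ be a lift of the holonomy with $\rho_0(c)$ diagonal. For $j=1,2$ choose a non-separating simple closed geodesic in the interior of $X_j$. It exhibits $K_j$ as an HNN extension of a non-abelian free group $H_j$ containing $c$, with a stable letter $f_j$. Here $f_jd_jf_j\inv \in H_j$, where $d_j \in H_j$ represents the chosen geodesic.

Let $T_j(\tau_j)$ have the same eigenvectors as $\rho_0(d_j)$, with eigenvalues $\tau_j$ and $\tau_j\inv$. Define $\rho$ on $K_j$ by $\rho=\rho_0$ on $H_j$ and $\rho(f_j)=\rho_0(f_j)T_j(\tau_j)$. Finally, define a representation $\rho_t$ of $\Gamma$ by
$$\rho_t(z)=\rho(z) \ \text{ for } z \in K_1, \qquad \rho_t(z)=D\rho(z)D\inv \ \text{ for } z \in K_2.$$
For positive real $\tau_1,\tau_2,t$, this is the holonomy of the surface obtained from $X$ by Fenchel--Nielsen twists along the three geodesics, see \cite{Goldman}.

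Let $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, so that $D\inv=t\inv JDJ\inv$. For $z \notin \cc$ put $M(z)=J\inv\rho(z)$ if $z \in K_1$, and $M(z)=\rho(z)J$ if $z \in K_2$. Let $u=z_0z_1\cdots z_{N-1}$ be an alternating product with $z_0 \in K_1$ and $N$ even. Then
\begin{equation}
\label{eqn surface trace}
t^{N/2}\tr\rho_t(u)=\tr(M(z_0)W), \qquad W=DM(z_1)D\cdots M(z_{N-1})D.
\end{equation}
Notice that $W=t^{N/2}\rho_t(z_1\cdots z_{N-1})J$ depends only on $N$ and on the product $z_1\cdots z_{N-1}$.

For $z \in K_j\setminus\cc$ we write
$$\alpha(z)=\alpha(M(z))=\pm[e_j,\rho(z)e_j].$$
This is a Laurent polynomial in $\tau_j$. It is non-zero at $\tau_j=1$, since $z$ fixes no endpoint of $\cA$. It has at most $C(\|z\|+1)$ zeros in $\C^\times$, because its degree is bounded by the word length of $z$. Multiplying $z$ on either side by $c$ multiplies $\alpha(z)$ by a non-zero constant. For $z,z'$ in the same $K_j$ with $z\inv z'\notin\cc$, the first columns of $M(z)$ and $M(z')$ have determinant $\pm\alpha(z\inv z')$. Similarly, if $z'z\inv\notin\cc$, the first rows have determinant $\pm\alpha(z'z\inv)$.

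The following lemma supplies substitutes for the two distinguished arcs of a marked word.

\begin{lem}
\label{lem markers}
Let $B' \geq 1$ and $j \in \{1,2\}$. There are $y_j \in K_j\setminus\cc$ with $\|y_j\| \leq CB'$, and a simple zero $\tau_j^* \in \C^\times$ of $\alpha(y_j)$, such that $\alpha(z)$ does not vanish at $\tau_j^*$ for any $z \in K_j\setminus\cc$ with $\|z\| \leq B'$.
\end{lem}

\begin{proof}
At most $CB'e^{B'}$ numbers have to be avoided. Let $p,p'$ be eigenvectors of $\rho_0(d_j)$, scaled so that $e_j=p+p'$. For $h \in H_j$ put $q_h=\rho_0(hf_j)\inv e_j$. Then
$$\alpha(hf_j)=\pm\big(\tau_j[q_h,p]+\tau_j\inv[q_h,p']\big).$$
Both coefficients are non-zero, since no lift of $\Lambda$ shares an endpoint with the axis of $d_j$. So $\alpha(hf_j)$ has two simple zeros, given by $\tau_j^2=-[q_h,p']/[q_h,p]$. This ratio determines the line spanned by $q_h$, and hence the coset $\cc h$.

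The group $H_j$ has exponential growth and $\cc$ has linear growth. So for a sufficiently large constant $C_1$, the elements $h$ with $\|h\| \leq C_1B'$ represent more cosets than there are numbers to avoid. One of them gives the required $y_j=hf_j$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm surfaces}}
Fix elements $k_1 \in K_1\setminus\cc$ and $k_2 \in K_2\setminus\cc$. Let $R$ be large, and take $B$ and $G$ from Lemma~\ref{lem family}. Let $B'=4B+C$ bound the norms of $k_1$ and $k_2$, of all arcs of elements of $G$, and of the quotients in Lemma~\ref{lem disagreement}. Choose $y_j$ and $\tau_j^*$ by Lemma~\ref{lem markers}. For $g \in G$ put
$$u_g=y_1\,y_2\,k_1^{i_1}\,g\,k_2^{i_2},$$
where $i_1,i_2 \in \{0,1\}$ are chosen to make this an alternating product ending in $K_2$. The exponents $i_1,i_2$ and the number $N$ of factors do not depend on $g$.

Suppose $g \neq g'$, and suppose that $u_g$ and $u_{g'}$ have the same length function. Their traces under $\rho_t$ then have equal squares for all positive real values of the three parameters, and hence identically.

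Let $E=\C(\tau_2)$. The expression (\ref{eqn surface trace}) for $u_g$ lies in $E[\tau_1^{\pm1},t]$. At $t=0$ it is the product of the polynomials $\alpha$ of the factors of $u_g$, and so it has a simple zero at $\tau_1=\tau_1^*$. By Hensel's lemma it vanishes for some $\tau_1 \in \tau_1^*+t\mathcal{O}$. After this substitution, $u_g$ and $u_{g'}$ give two chains $W,W'$ of length $N$, and $M_0=M(y_1)$ satisfies
$$\tr(M_0W)=\tr(M_0W')=0.$$

Compute $\xi'-\xi$ by Lemma~\ref{lem ends}(i), using the factorization in Lemma~\ref{lem disagreement}(i). Compute $\eta'-\eta$ by Lemma~\ref{lem ends}(ii), using the factorization in Lemma~\ref{lem disagreement}(ii). This is legitimate because $W'$ does not depend on the factorization.

The factor $y_2$ has index $1$, and both disagreements occur at larger indices. Hence $\Delta$ contains the factor $\alpha(y_2)^{-2}$, and $\Delta^*$ does not. Up to non-zero constants, every other factor in the numerators and denominators of $\Delta$ and $\Delta^*$ is the reduction of some $\alpha(z)$ with $\|z\| \leq B'$. For $z \in K_1$ this reduction is a non-zero complex number, by the choice of $\tau_1^*$. For $z \in K_2$ it is a Laurent polynomial in $\tau_2$ which does not vanish at $\tau_2^*$. Thus $\Delta$ and $\Delta^*$ are non-zero, and their orders at $\tau_2^*$ are $-2$ and $0$.

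By Lemma~\ref{lem balance} we have $\bar\beta\Delta+\bar\gamma\Delta^*=0$. But $\bar\beta$ and $\bar\gamma$ are non-zero complex numbers, since $\bar M_0$ does not involve $\tau_2$. This is a contradiction.

The elements $u_g$ therefore have pairwise different length functions. There are at least $e^R/(CR^3)$ of them, and the closed geodesic of each has length at most $\|u_g\| \leq R+C\log R$. Given a large $L$, choose $R=L-C\log L$. This yields at least $e^L/L^C$ distinct lengths up to $L$ whenever $X \notin \mathcal{E}$. The final statement of the theorem follows from the upper bound in Section~\ref{section fuchsian}(i). \qed

\end{document}
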